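\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Lifting of $R$-equivalence along simply connected torsors}
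\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.\ } Over a totally imaginary number field, a torsor under a simply connected group over any variety induces a bijection on $R$-equivalence classes. The same holds over fields such as $\mathbb{C}\lau{x,y}$, and over every number field if the base is a torus. As an application we determine $R$-equivalence on homogeneous spaces over number fields for several classes of stabilizers. For connected solvable stabilizers, the lower bound of Colliot-Th\'el\`ene and Kunyavski\u{\i} turns out to be exact.

\noindent{\scshape MSC.\ } 14M17 (Primary), 11E72, 14G05, 14D23 (Secondary)

\section*{Introduction}

Two rational points of a variety $X$ over a field $k$ are $R$-equivalent if a chain of rational curves defined over $k$ joins them. Our subject is the behaviour of the set of classes $X(k)/R$ under passage to a torsor. We begin with what our results give for homogeneous spaces.

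Let $H \subseteq G$ be connected linear algebraic groups over a field $k$ of characteristic $0$, and let $X^c$ be a smooth compactification of $X = G/H$. Let $S$ be the torus with character group $\Pic(X^c_{\bar k})$. Evaluating the universal torsor that is trivial at the base point gives a map
\[
\theta\colon X^c(k)/R \longrightarrow H^1(k,S).
\]

\begin{introtheorem}[Theorem~\ref{ThetaBijective}]\label{IntroTheta}
The map $\theta$ is bijective, and $X(k)/R = X^c(k)/R$, in each of the following cases.
\begin{enumerate}
\item[(a)] The group $H$ is solvable, and $k$ is a number field or the fraction field of a two-dimensional excellent strictly henselian local domain of residue characteristic $0$.
\item[(b)] The group $G$ is simply connected, the reductive quotient of $H$ is an inner form of a split group, and $k$ is a totally imaginary number field.
\end{enumerate}
\end{introtheorem}

If $X$ is a torus, then $\theta$ is bijective over every field by Colliot-Th\'el\`ene and Sansuc \cite{CTS77}. The case where $X$ is a reductive group is due to Gille over number fields \cite{Gil97}, see also \cite{CT08}, and was studied over two-dimensional fields in \cite{CTGP}. For general $X$, Colliot-Th\'el\`ene and Kunyavski\u{\i} \cite{CTK} proved that $S$ is flasque and that $\theta$ is surjective over ``good'' fields of cohomological dimension $2$, such as totally imaginary number fields. This left open whether $\theta$ is injective. Wittenberg's survey \cite{Wit} lists already the finiteness of $X(k)/R$ as a challenge once the stabilizer is non-trivial. Pirani showed that $\theta$ need not be surjective over other fields \cite{Pir23}, and computed $X(k)/R$ by birational methods for certain quotients by groups of multiplicative type \cite[\S3.1]{Pir24}.

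The difficulty is the following. A rational curve in $X$ is a family of $H$-torsors over an open subset of $\PP^1_k$ together with a trivialization of the induced family of $G$-torsors. The induced family is in general non-trivial, even if it is trivial at all closed points. We do not try to choose the family of $H$-torsors more carefully. We reparametrize it.

\begin{introtheorem}[Theorem~\ref{Kummer}]\label{IntroKummer}
Let $k$ be a totally imaginary number field and let $G$ be a simply connected $k$-group. Let $E$ be a $G$-bundle over an open neighborhood of $\{0,\infty\}$ in $\PP^1_k$. Then there are $b \in k^\times$ and $n \geq 1$ such that the pullback of $E$ along $s \mapsto bs^n$ is trivial over a neighborhood of $\{0,\infty\}$.
\end{introtheorem}

The proof has three steps.
\begin{enumerate}
\item[(I)] At a point $y$ where $E$ is not defined, the obstruction to extending $E$ is the absence of points on a flag variety over $k(y)$.
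\item[(II)] For suitable $b$ and $n$, this variety acquires a point after adjoining an $n$-th root of $y/b$.
\item[(III)] The pullback then extends to $\PP^1_k$, where bundles are classified.
\end{enumerate}
For (I) we use the extension and lifting theorems for bundles on quotient stacks from \cite{Wed}. Ramification of torsors over $k(t)$ was analyzed earlier through Bruhat--Tits theory by Gille \cite{Gil00}, who deduced a Hasse principle. Killing ramification by a rational base change is an idea known from conic bundles \cite{Yan}.

Since the covering fixes $0$ and $\infty$, we obtain the following statement.

\begin{introtheorem}[Theorem~\ref{LiftNonReal}, Theorem~\ref{LiftTorus}]\label{IntroLift}
Let $k$ be a number field and let $Y \to Z$ be a torsor under a simply connected $k$-group. Suppose that $k$ is totally imaginary, or that $Z$ is a torus and $Y(k) \neq \emptyset$. Then $Y(k)/R \to Z(k)/R$ is bijective.
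\end{introtheorem}

A related d\'evissage for homogeneous spaces was given by \v{C}esnavi\v{c}ius \cite{Ces}. It requires the relevant torsors over $k(t)$ to be trivial, a hypothesis that Theorem~\ref{IntroKummer} makes unnecessary over our fields.

Theorem~\ref{IntroLift} also applies to disconnected stabilizers. Let $G$ be simply connected. Over a totally imaginary number field, $(G/H)(k)/R$ depends only on $H$, for every closed subgroup $H$ (Corollary~\ref{OnlyH}). Over every number field we compute this set, and show that it is finite, for all commutative $H$ (Theorem~\ref{MultType}).

We do not prove that $\theta$ is injective for all connected $H$, and we do not treat function fields of complex surfaces. Remark~\ref{Limits} explains what is missing.

\subsection*{Notation}

All fields have characteristic $0$ and all algebraic groups are linear. Simply connected groups are understood to be semisimple. For an algebraic group $G$ we write $G^u$ for its unipotent radical and $\B G$ for its classifying stack. If $G$ is connected, then $G^{\rm ss}$ is the derived group of $G/G^u$ and $G^{\rm tor}$ is the largest toric quotient of $G$. We call $G$ \emph{quasi-trivial} if $G^{\rm ss}$ is simply connected and $G^{\rm tor}$ is a quasi-trivial torus.

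A \emph{flag variety} is the variety of parabolic subgroups of a given Galois-stable type in a connected reductive group. It may be a point.

We denote by $\Oc$ the semilocal ring of $\PP^1_k$ at $0$ and $\infty$. Thus $R$-equivalence on $X(k)$ is generated by the relations $c(0) \sim c(\infty)$ for $c \in X(\Oc)$.

\section{Preliminaries on $G$-bundles and $R$-equivalence}

\subsection{$G$-bundles on quotient stacks}

A $G$-bundle on $\B D$ is the same as a pair $(P,\lambda)$, where $P$ is a $G$-bundle over the base field and $\lambda\colon D \to \Aut_G(P)$ is a homomorphism. We use the following special cases of results in \cite[\S\S2.2, 3.3, 4.2]{Wed}. The second rests on work of Alper, Hall, and Rydh \cite{AHR}. For the third see also \cite{BN}.

\begin{theorem}\label{Bundles}
Let $G$ be a connected reductive group over a field $\ell$.
\begin{enumerate}
\item[(1)] Let $\GG_m$ act on a regular noetherian $\ell$-scheme $W$ of dimension $2$, and let $U \subseteq W$ be an invariant open subscheme whose complement has codimension $2$. Then every $G$-bundle on $[\GG_m\backslash U]$ extends to $[\GG_m\backslash W]$.
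\item[(2)] Let a diagonalizable group $D$ act on an $\ell$-algebra $B$, and let $I$ be an invariant ideal such that $(B^D,I^D)$ is a henselian pair. Then restriction from $[D\backslash \Spec B]$ to $[D\backslash \Spec B/I]$ is bijective on isomorphism classes of $G$-bundles. In particular, if $B/I = \ell$, then every $G$-bundle on $[D\backslash \Spec B]$ is a pullback from $\B D$.
\item[(3)] A $G$-bundle on $\PP^1_\ell$ that is trivial at a rational point is induced from a $\GG_m$-bundle by a cocharacter of $G$.
\end{enumerate}
\end{theorem}

\subsection{Admissible fields}

\begin{definition}
A field $k$ is called \emph{admissible} if it is of one of the following types.
\begin{enumerate}
\item[(N)] A number field.
\item[(L)] A $p$-adic field, or a field $k_0\lau{x}$ with $\operatorname{cd}(k_0) \leq 1$.
\item[(H)] The fraction field of a two-dimensional excellent henselian local domain with algebraically closed residue field of characteristic $0$.
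\end{enumerate}
It is called \emph{non-real} unless it is a number field with a real place.
\end{definition}

Each type is stable under finite extensions. For non-real fields, all conditions below that involve real places are void.

\begin{theorem}\label{Known}
Let $G$ be a simply connected group over an admissible field $k$.
\begin{enumerate}
\item[(1)] A $G$-bundle over $k$ that is trivial at all real places is trivial.
\item[(2)] One has $G(k)/R = 1$.
\end{enumerate}
\end{theorem}

For $p$-adic fields and number fields, (1) is the theorem of Kneser, Harder, and Chernousov. For $k_0\lau{x}$ and for type (H), both assertions are in \cite[\S1 and Theorem~4.5]{CTGP}. Assertion (2) for $p$-adic fields, and for number fields when $G$ has no anisotropic factor of type $E_6$, can be found in \cite{ChT}, \cite[\S\S8--9]{CT08}, and \cite[\S\S7--8]{Gil09}.

Such factors occur only if $k$ has a real place. For them, (2) follows from the Margulis--Platonov conjecture, proved in the preprint \cite{OAI}, because the $R$-trivial elements form a non-central normal subgroup. A reader who prefers not to use that preprint should exclude these factors in Theorem~\ref{LiftTorus} and its consequences.

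\subsection{Elementary facts on $R$-equivalence}

The next lemma is immediate from the definition.

\begin{lemma}\label{Easy}
Let $Y \to Z$ be a morphism of $k$-varieties such that $Y(\Oc) \to Z(\Oc)$ is surjective and the fiber over each $k$-point has exactly one $R$-equivalence class. Then $Y(k)/R \to Z(k)/R$ is bijective.
\end{lemma}

It applies to torsors under unipotent groups and under quasi-trivial tori. It also applies to $G/L \to G/H$ if $H = H^u \rtimes L$. Indeed, the fiber over a point with values in $k$ or $\Oc$ is a torsor under a form of $H^u$, and this form is a successive extension of vector groups.

\begin{remark}\label{Tori}
We recall some results of \cite{CTS77}. Every torus $Q$ has a resolution
\[
1 \to F \to P_1 \to Q \to 1
\]
with $P_1$ quasi-trivial and $F$ flasque, both split by the splitting field of $Q$. One has
\[
Q(k)/R = Q(k)/\operatorname{im} P_1(k) = H^1(k,F).
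\]
This group vanishes if $Q$ is split by a cyclic extension, in particular if $k = \RR$. It is finite for number fields and $p$-adic fields, and also for type (H) by \cite[\S3]{CTGP}. Finally, an $F$-torsor over an open subset of a smooth variety extends to the whole variety.
\end{remark}

\section{Good reduction of $G$-bundles}

In this section $\ell$ is any field and $G$ is a simply connected $\ell$-group. A $G$-bundle over $\ell\lau{u}$ has \emph{good reduction} if it extends to $\ell\pow{u}$.

\subsection{Bundles over Laurent series fields}

For $m \geq 1$ consider the root stack $\mathcal{R}_m := [\mu_m\backslash \Spec \ell\pow{u^{1/m}}]$. Its open point is $\Spec \ell\lau{u}$. Given a $G$-bundle $(P,\lambda)$ on $\B\mu_m$, we denote by $E(P,\lambda)$ its pullback along
\[
\Spec \ell\lau{u} \longrightarrow \mathcal{R}_m \longrightarrow \B\mu_m.
\]
This construction commutes with arbitrary extensions of $\ell$.

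\begin{proposition}\label{Criterion}
Every $G$-bundle over $\ell\lau{u}$ is of the form $E(P,\lambda)$ for some $m$. The bundle $E(P,\lambda)$ has good reduction if and only if $\lambda$ extends to a cocharacter $\GG_m \to \Aut_G(P)$.
\end{proposition}

\begin{proof}
By \cite{CGR}, a reductive group has a finite subgroup, defined over the base field, to which all its torsors over extension fields admit a reduction. A torsor under a finite group over $\ell\lau{u}$ extends to some $\mathcal{R}_m$ by Abhyankar's lemma. By Theorem~\ref{Bundles}~(2), every $G$-bundle on $\mathcal{R}_m$ is a pullback from $\B\mu_m$. This proves the first assertion.

If $\lambda$ extends, then $E(P,\lambda)$ is a pullback along a map $\Spec\ell\lau{u} \to \B\GG_m$. By Hilbert's Theorem~90 it is the constant bundle $P$.

Conversely, suppose that $E(P,\lambda)$ has good reduction. Set
\[
B := \ell\pow{u}[x_1,x_2]/(x_1^m x_2 - u), \qquad \deg x_1 = 1, \quad \deg x_2 = -m,
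\]
and $\mathcal{W} := [\GG_m\backslash\Spec B]$. This is a weighted version of the stack that defines S-completeness in \cite{AHH}. The ring $B$ is regular of dimension $2$, and its degree $0$ part is $\ell\pow{u}$. The open substacks $\{x_1 \neq 0\}$ and $\{x_2 \neq 0\}$ are $\Spec\ell\pow{u}$ and $\mathcal{R}_m$. They intersect in $\Spec\ell\lau{u}$.

We glue an extension of $E(P,\lambda)$ on the first substack to the pullback of $(P,\lambda)$ on the second. By Theorem~\ref{Bundles}~(1) the result extends to $\mathcal{W}$. By Theorem~\ref{Bundles}~(2), applied with $I = (x_1,x_2)$, the extension is the pullback of a bundle $(P',\nu)$ on $\B\GG_m$. Restricting to the point $(x_1,x_2) = (0,1)$, whose stabilizer is $\mu_m$, gives $(P,\lambda) \cong (P',\nu|_{\mu_m})$.
\end{proof}

\subsection{The flag variety attached to a bundle}

\begin{proposition}\label{Flag}
Let $E$ be a $G$-bundle over $\ell\lau{u}$. There is a flag variety $V$ over $\ell$ with the following property. For every field extension $\ell'/\ell$, the bundle $E$ has good reduction over $\ell'\lau{u}$ if and only if $V(\ell') \neq \emptyset$.
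\end{proposition}

\begin{proof}
Write $E = E(P,\lambda)$ and $G' := \Aut_G(P)$. Since $G'$ is simply connected, the centralizer $M$ of $\lambda$ is connected reductive by Steinberg's theorem. Call a cocharacter $\nu$ of $G'$ extending $\lambda$ \emph{small} if its weights on the Lie algebra of $G'$ lie in $[-m,m]$.

\emph{If $\lambda$ extends over $\ell'$, then it has a small extension over $\ell'$.} Let $S'$ be a maximal split torus of $G'_{\ell'}$ containing an extension $\nu$. All elements of $\nu + mX_*(S')$ extend $\lambda$. So we may assume that $\nu$ is shortest in this coset, for a Euclidean norm invariant under the relative Weyl group. For a relative root $a$, the coroot $a^\vee$ lies in $X_*(S')$ \cite[Theorem~C.2.15]{CGP}, and
\[
|\nu - ma^\vee|^2 = |\nu|^2 - m\,(\langle a,\nu\rangle - m)\,|a^\vee|^2.
\]
Hence $\langle a,\nu\rangle \leq m$ for all $a$, and $\nu$ is small.

\emph{Over $\bar\ell$, the small extensions form exactly one $M$-conjugacy class.} Fix a maximal torus $T$ of $M_{\bar\ell}$. It contains the image of $\lambda$ and is maximal in $G'_{\bar\ell}$. Let $W$ be the Weyl group of $G'_{\bar\ell}$. Every extension of $\lambda$ takes values in $M$, so it can be conjugated into $T$.

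As $\nu$ runs through the extensions with values in $T$, the point $\nu/m$ runs through a coset of $X_*(T)$, which is the coroot lattice. The extension is small if and only if $\nu/m \in W\cdot C$, where $C$ is the closed fundamental alcove. Each orbit of $W \ltimes X_*(T)$ meets $C$ in exactly one point. Therefore small extensions exist, and any two of them in $T$ are conjugate under an element of $W$. Such an element fixes $\lambda$, so it is represented in $M$.

Smallness is preserved by the Galois group. Hence the parabolic subgroups $P_M(\nu)$ of $M$ attached to small extensions form a flag variety $V$ over $\ell$. The fiber of $\nu \mapsto P_M(\nu)$ over a point of $V(\ell')$ is a torsor under the unipotent radical of the corresponding parabolic subgroup, so it has an $\ell'$-point. Thus $V(\ell') \neq \emptyset$ if and only if $\lambda$ has a small extension over $\ell'$. We conclude by Proposition~\ref{Criterion}.
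\end{proof}

\section{Trivialization by Kummer coverings}

From now on $k$ is an admissible field.

\subsection{Radical extensions}

\begin{lemma}\label{Radical}
Suppose we are given finitely many triples $(K,y,\beta)$, where $K/k$ is a finite extension, $y \in K^\times$, and $\beta \in \Br(K)$. Then there are an even integer $n > 0$ and an element $b \in k^\times$, positive at all real places, with the following property. For each triple and each field $K' = K(z)$ with $bz^n = y$, the class $\beta_{K'}$ vanishes at all finite places in type \textup{(N)}, and vanishes in types \textup{(L)} and \textup{(H)}.
\end{lemma}

\begin{proof}
Let $N$ be an even integer killing all the classes $\beta$. We use the following observation.
\begin{enumerate}
\item[$(*)$] Let $\omega$ be a normalized discrete valuation of $K$ such that $\omega(y/b) \neq 0$ and $N\omega(y/b)$ divides $n$. Then each extension of $\omega$ to $K'$ has ramification index divisible by $N$.
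\end{enumerate}
Indeed, if $e$ is this index, then $n$ divides $e\,\omega(y/b)$.

In type (N), each $\beta$ is non-zero at only finitely many finite places $\omega$. Choose a positive integer $b$ with $\omega(b) > \omega(y)$ at all of them, and then choose $n$ as in $(*)$. The local invariants at these places are multiplied by multiples of $N$, so they vanish.

In type (L), let $b$ be a high power of a uniformizer. The Brauer groups of $K$ and $K'$ are detected by the local invariant, respectively by the residue, and $(*)$ applies again.

Now let $k$ be the fraction field of a domain $A_0$ as in (H). For each triple, let $A$ be the normalization of $A_0$ in $K$. Choose $c \neq 0$ in the maximal ideal of $A_0$ that lies in every height one prime of every $A$ at which $\beta$ ramifies or $y$ is not a unit. Let $\mathcal{X} \to \Spec A$ be a proper birational regular model on which $D := \operatorname{div}(c)_{\rm red}$ has strict normal crossings. Then $\beta$ is unramified and $y$ is a unit outside $D$.

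Take $b := c^r$, with $r$ so large that $f := b/y$ has positive multiplicity along every component of $D$. Let $n$ be $N$ times the product of all these multiplicities, over all triples. Note that $f$ is an $n$-th power in $K'$.

We claim that $\beta_{K'}$ is unramified at every discrete valuation $\omega'$ of $K'$ that has a center $x$ on $\mathcal{X}$. This is clear if $x \notin D$. If $x$ is a generic point of $D$, it follows from $(*)$.

Let $x \in D$ be closed. The completion $K'_{\omega'}$ contains the henselization of the local ring at $x$, which is strictly henselian. By purity, $\beta$ vanishes over the fraction field of this henselization if $D$ has one branch at $x$. If $D$ has two branches $t_1t_2 = 0$, then $\beta$ becomes a multiple of the symbol $(t_1,t_2)_N$, and $f$ becomes $t_1^{a_1}t_2^{a_2}$ times an $n$-th power. Put
\[
d := \gcd(a_1,a_2), \qquad g := t_1^{a_1/d}t_2^{a_2/d}.
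\]
Then $g^d$ is an $n$-th power in $K'_{\omega'}$. Since $Nd$ divides $n$ and all roots of unity lie in $k$, the element $g$ is an $N$-th power there. Moreover $(t_1,t_2)_N = (g,h)_N$ for a Laurent monomial $h$, because the exponents of $g$ are coprime. So $\beta$ vanishes over $K'_{\omega'}$, which proves the claim.

It follows that $\beta_{K'}$ lies in the Brauer group of a proper birational regular model of the normalization of $A$ in $K'$. This group is zero by \cite[\S1]{CTOP}.
\end{proof}

\begin{corollary}\label{RadicalFlag}
Suppose we are given finitely many triples $(\ell,y,V)$, where $\ell/k$ is a finite extension, $y \in \ell^\times$, and $V$ is a flag variety over $\ell$. Assume that $V(\ell_w) \neq \emptyset$ for each real place $w$ of $\ell$ at which $y > 0$. Then there are $b \in k^\times$ and $n \geq 1$ such that, for each triple, $V$ has a point over every field $\ell' = \ell(z)$ with $bz^n = y$.
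\end{corollary}

\begin{proof}
We may regard $V$ as a flag variety of an adjoint group $M$. Let $M_0$ be its quasi-split inner form, let $\widetilde M_0$ be the simply connected cover of $M_0$, and let $\mu$ be the center of $\widetilde M_0$. If $T$ is a maximal torus in a Borel subgroup of $\widetilde M_0$, then $T$ and $T/\mu$ are quasi-trivial. Hence there is an injection
\[
H^2(\ell,\mu) \hookrightarrow H^2(\ell,T) = \prod_j \Br(K_j)
\]
for certain finite extensions $K_j/\ell$, and it stays injective over all extensions of $\ell$. Let $(\beta_j)$ be the image of the class of $M$ under $H^1(\ell,M_0) \to H^2(\ell,\mu)$. We apply Lemma~\ref{Radical} to all the triples $(K_j,y,\beta_j)$.

In types (L) and (H), the class of $M_{\ell'}$ then lifts to $H^1(\ell',\widetilde M_0)$, which is trivial. So $M_{\ell'}$ is quasi-split and $V(\ell') \neq \emptyset$.

In type (N), the same argument gives a point of $V$ at each finite place of $\ell'$. At a real place of $\ell'$ we have $y = bz^n > 0$, so there is a point by assumption. Flag varieties satisfy the Hasse principle by a theorem of Harder, see \cite[\S7]{Bor}. Hence $V(\ell') \neq \emptyset$.
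\end{proof}

\subsection{Bundles on open subsets of the projective line}

\begin{theorem}\label{Kummer}
Let $G$ be a simply connected group over an admissible field $k$. Let $U \subseteq \PP^1_k$ be an open neighborhood of $\{0,\infty\}$, and let $E$ be a $G$-bundle over $U$ such that
\begin{enumerate}
\item[(a)] the fiber $E_0$ is trivial, and
\item[(b)] for each real place $v$, the fiber $E_t$ is trivial for all but finitely many positive $t \in k_v$.
\end{enumerate}
Then there is a map $\varphi\colon \PP^1_k \to \PP^1_k$, $s \mapsto bs^n$, with $b \in k^\times$ and $n \geq 1$, such that $\varphi^*E$ is trivial over $\Oc$.
\end{theorem}

If $k$ is non-real, both hypotheses hold automatically.

\begin{proof}
Let $y$ be a closed point outside $U$. We view it as a non-zero element of its residue field $\ell$. The completed local ring at $y$ is $\ell\pow{u}$ with $u = t - y$. Let $V_y$ be the flag variety attached to $E$ over $\ell\lau{u}$ by Proposition~\ref{Flag}.

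Let $w$ be a real place of $\ell$ with $y > 0$. By (b), the bundle $E$ has semialgebraic sections over small intervals on both sides of $y$. So it is trivial over both real closures of $\ell_w\lau{u}$. This field has virtual cohomological dimension $1$. Over such a field, a torsor under a connected group that is trivial over all real closures is trivial \cite{Sch}. In particular $E$ has good reduction over $\ell_w\lau{u}$, and therefore $V_y(\ell_w) \neq \emptyset$.

Choose $b$ and $n$ by Corollary~\ref{RadicalFlag} for the triples $(\ell,y,V_y)$. The map $\varphi$ is \'etale at each point $z$ above $y$, so the completed local ring at $z$ is $\ell(z)\pow{u}$. By Proposition~\ref{Flag}, the bundle $\varphi^*E$ has good reduction at $z$.

By formal gluing, $\varphi^*E$ extends to a $G$-bundle on $\PP^1_k$. This bundle is trivial at $0$. By Theorem~\ref{Bundles}~(3) it is induced from a $\GG_m$-bundle, so it is trivial over $\Oc$.
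\end{proof}

\begin{remark}
The covering cannot be omitted. For a central division algebra $\Delta \neq k$, the equation $\operatorname{Nrd}(x) = (1-t)/(1+t)$ defines an $\mathrm{SL}_1(\Delta)$-bundle with no section over $k(t)$. Indeed, the order of a reduced norm at $t = 1$ is divisible by the degree of $\Delta$.
\end{remark}

\section{Lifting of $R$-equivalence}

\subsection{Torsors over arbitrary varieties}

\begin{theorem}\label{LiftNonReal}
Let $k$ be a non-real admissible field and let $Y \to Z$ be a torsor under a quasi-trivial $k$-group $G$. Then $Y(k)/R \to Z(k)/R$ is bijective.
\end{theorem}

\begin{proof}
The morphism is a composition of torsors under $G^u$, $G^{\rm ss}$, and $G^{\rm tor}$. By Lemma~\ref{Easy} we may assume that $G$ is simply connected. By Theorem~\ref{Known}, the fiber over each $k$-point has exactly one $R$-equivalence class.

Let $c \in Z(\Oc)$. Theorem~\ref{Kummer}, applied to $c^*Y$, shows that $c \circ \varphi$ lifts to $Y(\Oc)$ for some $\varphi$. Since $\varphi$ fixes $0$ and $\infty$, the lift joins the fibers over $c(0)$ and $c(\infty)$.
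\end{proof}

\begin{corollary}\label{OnlyH}
Let $k$ be a non-real admissible field. Let $H$ be any algebraic $k$-group, embedded in two quasi-trivial groups $G_1$ and $G_2$. Then
\[
(G_1/H)(k)/R \cong (G_2/H)(k)/R.
\]
\end{corollary}

\begin{proof}
The variety $(G_1 \times G_2)/H$ is a $G_2$-torsor over $G_1/H$ and a $G_1$-torsor over $G_2/H$.
\end{proof}

\subsection{Torsors over tori}

In the presence of real places, we need curves whose real points satisfy hypothesis~(b) of Theorem~\ref{Kummer}. On a torus we construct them by making all required sign changes at the same time.

\begin{lemma}\label{RealPath}
Let $P$ be a quasi-trivial torus over a number field $k$, and let $p \in P(k)$. There is $c \in P(\Oc)$ with $c(0) = 1$ and $c(\infty) = p$ that has the following property. For each real place $v$ and all but finitely many positive $t \in k_v$, the point $c(t)$ lies in the connected component of $1$ or of $p$ in $P(k_v)$.
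\end{lemma}

\begin{proof}
Write $P = \Res_{B/k}\GG_m$ with $B$ \'etale, and let $L/k$ be a finite Galois extension splitting $B$. Fix a real place $v$. Let $K$ be the decomposition field of a place of $L$ above $v$, and let $w$ be the induced place of $K$. Then $K_w = k_v$, and $B \otimes K$ has the same idempotents as $B \otimes k_v$. Let $e \in B \otimes K$ be the idempotent that cuts out the real factors of $B \otimes k_v$ on which $p < 0$.

Choose $y \in K^\times$ positive at $w$ and negative at all other real places of $K$. Put
\[
f(t) := \frac{1 - t/y}{1+t}, \qquad c_v(t) := N_{B \otimes K/B}\bigl(1 - e + e f(t)\bigr).
\]
Then $c_v \in P(\Oc)$ and $c_v(0) = 1$.

At a real place of $k$, and for $0 < t \leq \infty$, the norm is a product of local norms. A complex place of $K$ contributes a point of the identity component. So does a real place different from $w$, since $f(t) > 0$ there. The place $w$ contributes a point of the identity component for $t < y$, and a point of the component of $p$ for $t > y$.

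Hence $p' := p \prod_v c_v(\infty)^{-1}$ is totally positive, and we can take
\[
c(t) := \frac{1 + tp'}{1+t}\prod_v c_v(t). \qedhere
\]
\end{proof}

\begin{theorem}\label{LiftTorus}
Let $Z$ be a torus over an admissible field $k$. Let $Y \to Z$ be a torsor under a simply connected $k$-group, with $Y(k) \neq \emptyset$. Then $Y(k)/R \to Z(k)/R$ is bijective.
\end{theorem}

\begin{proof}
By Theorem~\ref{LiftNonReal} we may assume that $k$ is a number field. Let $\pi\colon P_1 \to Z$ be a resolution as in Remark~\ref{Tori}. For a real place $v$, the isomorphism class of the fiber of $Y$ is locally constant on $Z(k_v)$. So the image $\Omega_v$ of $Y(k_v)$ is a non-empty union of connected components.

The map $P_1(k_v) \to Z(k_v)$ is surjective for real $v$, and $P_1$ satisfies weak approximation. Hence every $R$-equivalence class in $Z(k)$ contains a point lying in all $\Omega_v$. Such a point lifts to $Y(k)$ by Theorem~\ref{Known}~(1). This proves surjectivity.

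Now consider two points of $Y(k)$ whose images $z,z'$ are $R$-equivalent. Write $z' = z\,\pi(p)$ and choose $c$ by Lemma~\ref{RealPath}. The curve $\gamma := z\,\pi(c)$ joins $z$ to $z'$. For almost all positive $t \in k_v$, the point $\gamma(t)$ lies in the component of $z$ or of $z'$, hence in $\Omega_v$. Therefore Theorem~\ref{Kummer} applies to $\gamma^*Y$ and gives a curve in $Y$ joining the fibers over $z$ and $z'$. We conclude by Theorem~\ref{Known}~(2).
\end{proof}

\section{Applications to homogeneous spaces}

\subsection{Stabilizers of multiplicative type}

Let $A$ be a $k$-group of multiplicative type. Choose an embedding of $A$ in a quasi-trivial torus $P$. Put $Q := P/A$, and let $F$ be the flasque torus in a resolution of $Q$.

\begin{theorem}\label{MultType}
Let $G$ be a quasi-trivial group over an admissible field $k$. Let $H \subseteq G$ be a closed subgroup such that $A := H/H^u$ is of multiplicative type, and put $X := G/H$. Then there is a bijection
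\[
\delta\colon X(k)/R \longrightarrow Q(k)/R = H^1(k,F).
\]
In particular, $X(k)/R$ is finite if $k$ is of type \textup{(N)} or \textup{(H)}.
\end{theorem}

The hypothesis holds if $H$ is commutative, and also if $H$ is connected and solvable.

\begin{proof}
Write $H = H^u \rtimes A$ and consider the morphisms
\[
X \longleftarrow G/A \longleftarrow Y := (G \times P)/A \longrightarrow Z := (G^{\rm tor} \times P)/A \longrightarrow Q.
\]
The second is a $P$-torsor and the last is a $G^{\rm tor}$-torsor. By Lemma~\ref{Easy}, these two and the first are bijective on $R$-equivalence classes.

The variety $Z$ is a torus. As $A$ acts freely on $P$, the morphism $Y \to Z$ is a torsor under the kernel of $G \to G^{\rm tor}$. So it is the composition of a $G^u$-torsor and a $G^{\rm ss}$-torsor. We conclude by Lemma~\ref{Easy} and Theorem~\ref{LiftTorus}.
\end{proof}

The map $\delta$ commutes with extensions of $k$, and $H^1(\RR,F) = 0$. This gives the exact defect of the local-global principle for $R$-equivalence.

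\begin{corollary}
If $k$ is a number field in Theorem~\ref{MultType}, then the non-empty fibers of
\[
X(k)/R \longrightarrow \prod_{v \textup{ finite}} X(k_v)/R
\]
are principal homogeneous under the kernel of $H^1(k,F) \to \prod_v H^1(k_v,F)$.
\end{corollary}

\subsection{Stabilizers of inner type}

In this subsection $k$ is a totally imaginary number field. For a maximal torus $T$ of a reductive group, $T^{\rm sc}$ denotes its inverse image in the simply connected cover of the derived group.

\begin{lemma}\label{Reduce}
Let $T$ be a maximal torus of a connected reductive $k$-group $H$. Let $\Sigma$ be a non-empty set of finite places at which $T^{\rm sc}$ is anisotropic. Then every $H$-bundle over $k$ that is trivial at all places outside $\Sigma$ has a reduction to $T$.
\end{lemma}

\begin{proof}
The variety of reductions is a homogeneous space under a simply connected group, and its geometric stabilizer is $T^{\rm sc}$. It has local points outside $\Sigma$ by assumption. It has local points at $v \in \Sigma$ because $H^1(k_v,T) \to H^1(k_v,H)$ is surjective for elliptic tori \cite[Lemma~10.2]{Kot}. The Hasse principle holds for such a space as soon as the torus is anisotropic at one place \cite[Theorem~7.3]{Bor}.
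\end{proof}

\begin{theorem}\label{Inner}
Let $G$ be quasi-trivial, and let $H \subseteq G$ be a connected subgroup such that $H/H^u$ is an inner form of a split group. Then $(G/H)(k)/R$ has one element.
\end{theorem}

\begin{proof}
By Lemma~\ref{Easy} we may assume that $H$ is reductive. It is the twist of a split group $H_0$ by a class $\zeta \in H^1(k,H_0^{\rm ad})$. Let $x \in (G/H)(k)$, and let $\xi \in H^1(k,H)$ be the class of the fiber of $G$ over $x$. Choose a non-empty finite set $\Sigma$ of finite places outside of which $\zeta$ and $\xi$ are locally trivial.

Let $w$ be a Coxeter element in the Weyl group of $H_0$, and let $h$ be its order. There is a cyclic extension $L/k$ of degree $h$ with local degree $h$ at all places of $\Sigma$ \cite[Chapter~X]{AT}. Let $T$ be the twist of a split maximal torus of $H_0$ by an isomorphism $\operatorname{Gal}(L/k) \cong \langle w\rangle$. Every twist by a cocycle with values in the Weyl group occurs as a maximal torus of $H_0$ \cite{Gil04b}. Since $w$ fixes no non-zero vector in the coroot lattice, $T^{\rm sc}$ is anisotropic at all places of $\Sigma$.

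By Lemma~\ref{Reduce}, the class $\zeta$ comes from the image of $T$ in $H_0^{\rm ad}$. So $T$ embeds in $H$. A second application of the lemma shows that $\xi$ comes from $T$. This means that $x$ lifts to $(G/T)(k)$.

As $T$ is split by the cyclic extension $L$, we may choose $P$ and $Q$ in Theorem~\ref{MultType} split by $L$. Then $(G/T)(k)/R$ has one element by Remark~\ref{Tori}. Hence $x$ is $R$-equivalent to the base point.
\end{proof}

By \cite[Lemme~1.5]{CTK}, a homogeneous space of a connected group with connected stabilizers is also homogeneous under a quasi-trivial group with connected stabilizers. The new stabilizers are central extensions of the old ones by a torus. Choosing a totally imaginary field over which there is a point whose stabilizer has split reductive quotient, we obtain the following.

\begin{corollary}
Let $X$ be a homogeneous space of a connected group over a number field, with connected geometric stabilizers. There is a finite extension $k_1$ of the base field such that $X(k')/R$ has one element for every finite extension $k'/k_1$.
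\end{corollary}

\subsection{The universal torsor}

We return to the notation $X = G/H$, $X^c$, $S$, and $\theta$ of the introduction, with $G$ and $H$ connected. The next lemma holds over any field; compare \cite[\S3.1]{Pir24}.

\begin{lemma}\label{Boundary}
The map $X(k)/R \to X^c(k)/R$ is surjective.
\end{lemma}

\begin{proof}
Let $x \in X^c(k)$. Choose a $k\pow{u}$-point $\gamma$ of $X^c$ through $x$ whose generic point lies in $X$. It defines an $H$-bundle over $k\lau{u}$. This bundle reduces to a finite $k$-subgroup of a Levi subgroup of $H$ \cite{CGR}. After replacing $u$ by a root of $u$, we may therefore assume that it is constant.

The induced constant $G$-bundle has a point over $k\lau{u}$, hence over $k$ \cite{Flo}. Thus $\gamma = g x_1$ with $x_1 \in X(k)$ and $g \in G(k\lau{u})$. The map $G(k)/R \to G(k\lau{u})/R$ is bijective \cite{Gil04a}. So $\gamma$ is $R$-equivalent over $k\lau{u}$ to a point of $X(k)$. Since $R$-equivalence specializes on proper varieties \cite{Kol}, the point $x$ is $R$-equivalent to the same point.
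\end{proof}

\begin{theorem}\label{ThetaBijective}
Suppose that one of the following conditions holds.
\begin{enumerate}
\item[(a)] The field $k$ is admissible and $H$ is solvable.
\item[(b)] The field $k$ is a totally imaginary number field, $G$ is quasi-trivial, and $H/H^u$ is an inner form of a split group.
\end{enumerate}
Then both maps $X(k)/R \to X^c(k)/R \xrightarrow{\ \theta\ } H^1(k,S)$ are bijective.
\end{theorem}

\begin{proof}
By Lemma~\ref{Boundary} it suffices to show that the composition is bijective. In case (a) we may also assume that $G$ is quasi-trivial, since the new stabilizer is again connected and solvable.

Let $P$, $Q$, and $F$ be attached to $A := H^{\rm tor}$ as above. Up to permutation modules, $\Pic(X^c_{\bar k})$ depends only on $A$ and not on the quasi-trivial group $G$ \cite[Th\'eor\`eme~5.1]{CTK}. Comparing $X$ with the torus $Q = P/A$ gives an isomorphism $H^1(k,S) \cong H^1(k,F)$.

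In case (b) the torus $A$ is split. So this group vanishes, and we conclude by Theorem~\ref{Inner}.

In case (a), the morphism $Y \to X$ in the proof of Theorem~\ref{MultType} has a rational section. We get a morphism $\psi\colon X' \to Q$ on a dense open subset $X' \subseteq X$ such that $\delta(x)$ is the class of $\psi(x)$ for $x \in X'(k)$. The pullback of $P_1 \to Q$ along $\psi$ extends to an $F$-torsor $\mathcal{F}$ on $X^c$.

Evaluation of $\mathcal{F}$ is constant on $R$-equivalence classes and agrees with $\delta$ on $X'(k)$. Every class in $X(k)$ meets $X'$, because $G$ is unirational. Hence the two maps agree on $X(k)$. In particular $\mathcal{F}$ is trivial at the base point. It is therefore the pushout of the universal torsor along a homomorphism $S \to F$ \cite[\S2]{CTS87}.

Thus the bijection $\delta$ factors through $X(k)/R \to H^1(k,S)$, and the latter map is injective. If $k$ is a number field, its source and target are finite of the same cardinality, so it is bijective. If $k$ is non-real, it is surjective by \cite[\S6]{CTK}.
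\end{proof}

\begin{remark}\label{Limits}
Let $k$ be a totally imaginary number field and let $H$ be an arbitrary connected group. Corollary~\ref{OnlyH} reduces the computation of $X(k)/R$ to the case $G = \GL_r$. What remains is to join $H$-torsors by families over $\Oc$. For this one has to lift families of torsors under the abelianization of $H$, which imposes bounds on the indices of Brauer classes over rational function fields. Our method does not give such bounds.

Over the function field of a complex surface, the obstacle is Lemma~\ref{Radical}. There a Brauer class need not vanish once its ramification has been killed.
\end{remark}

\begin{thebibliography}{CTS87}

\bibitem[AHH]{AHH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[AHR]{AHR} J.~Alper, J.~Hall, D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, arXiv:1912.06162.

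\bibitem[AT]{AT} E.~Artin, J.~Tate, \emph{Class field theory}, AMS Chelsea, 2009.

\bibitem[BN]{BN} I.~Biswas, D.~S.~Nagaraj, \emph{Principal bundles over the projective line}, J. Algebra 322 (2009).

\bibitem[Bor]{Bor} M.~Borovoi, \emph{Abelianization of the second nonabelian Galois cohomology}, Duke Math. J. 72 (1993).

\bibitem[\v{C}es]{Ces} K.~\v{C}esnavi\v{c}ius, \emph{Kneser--Tits over fields of cohomological dimension $\le 2$}, with an appendix by A.~Bouthier and F.~Scavia, arXiv:2611.27803.

\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber, G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[CGR]{CGR} V.~Chernousov, P.~Gille, Z.~Reichstein, \emph{Reduction of structure for torsors over semilocal rings}, Manuscripta Math. 126 (2008).

\bibitem[ChT]{ChT} V.~Chernousov, L.~Timoshenko, \emph{On the group of $R$-equivalence classes of semisimple groups over arithmetic fields}, Algebra i Analiz 11 (1999).

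\bibitem[CT08]{CT08} J.-L.~Colliot-Th\'el\`ene, \emph{R\'esolutions flasques des groupes lin\'eaires connexes}, J. reine angew. Math. 618 (2008).

\bibitem[CTGP]{CTGP} J.-L.~Colliot-Th\'el\`ene, P.~Gille, R.~Parimala, \emph{Arithmetic of linear algebraic groups over two-dimensional geometric fields}, Duke Math. J. 121 (2004).

\bibitem[CTK]{CTK} J.-L.~Colliot-Th\'el\`ene, B.~Kunyavski\u{\i}, \emph{Groupe de Picard et groupe de Brauer des compactifications lisses d'espaces homog\`enes}, J. Algebraic Geom. 15 (2006).

\bibitem[CTOP]{CTOP} J.-L.~Colliot-Th\'el\`ene, M.~Ojanguren, R.~Parimala, \emph{Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes}, in: Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002.

\bibitem[CTS77]{CTS77} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

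\bibitem[CTS87]{CTS87} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987).

\bibitem[Flo]{Flo} M.~Florence, \emph{Points rationnels sur les espaces homog\`enes et leurs compactifications}, Transform. Groups 11 (2006).

\bibitem[Gil97]{Gil97} P.~Gille, \emph{La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ. Math. IH\'ES 86 (1997).

\bibitem[Gil00]{Gil00} P.~Gille, \emph{D\'ecomposition de Bruhat--Tits et principe de Hasse}, J. reine angew. Math. 518 (2000).

\bibitem[Gil04a]{Gil04a} P.~Gille, \emph{Sp\'ecialisation de la $R$-\'equivalence pour les groupes r\'eductifs}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem[Gil04b]{Gil04b} P.~Gille, \emph{Type des tores maximaux des groupes semi-simples}, J. Ramanujan Math. Soc. 19 (2004).

\bibitem[Gil09]{Gil09} P.~Gille, \emph{Le probl\`eme de Kneser--Tits}, S\'eminaire Bourbaki, Ast\'erisque 326 (2009).

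\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. 40 (2004).

\bibitem[Kot]{Kot} R.~Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem[OAI]{OAI} OpenAI, \emph{The Margulis--Platonov conjecture over number fields}, preprint, September 2026, github.com/openai/math.

\bibitem[Pir23]{Pir23} M.~Pirani, \emph{Non-surjectivity of the universal torsor evaluation map for homogeneous spaces}, arXiv:2311.15353.

\bibitem[Pir24]{Pir24} M.~Pirani, \emph{Flasque quasi-resolutions of algebraic varieties}, arXiv:2402.18418.

\bibitem[Sch]{Sch} C.~Scheiderer, \emph{Hasse principles and approximation theorems for homogeneous spaces over fields of virtual cohomological dimension one}, Invent. Math. 125 (1996).

\bibitem[Wed]{Wed} T.~Wedhorn, \emph{Extension and lifting of $G$-bundles for stacks}, arXiv preprint, 2023.

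\bibitem[Wit]{Wit} O.~Wittenberg, \emph{Rational points and zero-cycles on rationally connected varieties over number fields}, arXiv:1604.08543.

\bibitem[Yan]{Yan} V.~Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles and splitting fields of simple central algebras}, Dokl. Akad. Nauk BSSR 29 (1985).

\end{thebibliography}

\end{document}
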